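\documentclass[twoside,12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\title{On Bordism and the Mapping Class Groups\\ of Simply Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{dfn}{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\lra{\longrightarrow}
\def\mcg{\pi_0{\it Diff}(M)}
\def\smcg{\pi_0S{\it Diff}(M)}
\def\cG{\mathcal G}
\def\cK{\mathcal K}
\def\cC{\mathcal C}
\def\cX{\mathcal X}
\def\St{{\it String}}
\def\Sp{{\it Spin}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\maketitle

\begin{abstract}
We describe the mapping class group of an arbitrary closed simply connected
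smooth manifold $M$ of dimension at least five by means of a group $\Pi(M)$,
built from the self-equivalences and the bordism of the normal type of $M$. In
odd dimensions the mapping class group is the kernel of a signature or Arf
invariant on $\Pi(M)$. In even dimensions it is a central extension of $\Pi(M)$
by a cyclic group of homotopy spheres. We then compute the Torelli group of every
closed 2-connected 7-manifold.
\end{abstract}

\section{Introduction}

This paper is about the mapping class group $\mcg$ of a closed simply connected
smooth manifold $M$ of dimension $m\geq5$. For $M=S^3\times S^3$, Krylov
\cite{Krylov} identified this group with a central extension of the Jacobi group
by $\Theta_7$. Exact descriptions have since been found for several families of
manifolds, mostly of even dimension (see \S2.1). We give a description that
applies to every $M$.

There are two parts. In the first we attach to $M$ a group $\Pi(M)$ which is
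defined by homotopy theory. Its elements are self-equivalences of the normal type
of $M$ together with a bordism. Theorem~\ref{main} says that for odd $m$
$$\mcg\cong\ker\big(\sigma:\Pi(M)\lra L\big),$$
where $L$ is $\Z$, $\Z_2$ or $0$ and $\sigma$ is a signature or an Arf invariant.
This is an isomorphism of groups, so it includes all the extension data. For even
$m$ the theorem says that $\Pi(M)$ is the quotient of $\mcg$ by the image of the
cyclic group $bP_{m+2}$. We do not compute the class of this last central
extension.

In the second part we carry out the computation for all closed 2-connected
7-manifolds, with no restriction on torsion. The action of their mapping class
groups on homology was found by Crowley and Nordstr\"om \cite{CN}.
Theorem~\ref{seven} determines the kernel of this action. The answer involves
quadratic functions, which are realized by framings of $SU(3)$, and it depends on
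whether the spin characteristic class of $M$ is divisible by four.

\section{A description of the group $\mcg$}

In this part $M$ is closed, oriented and simply connected, $m=\dim M\geq5$ and
$n=[m/2]$. We start with earlier results and the facts from surgery theory that we
need. The group $\Pi(M)$ is defined in \S2.2. Bordisms of odd and even dimension
are studied in \S2.3, and in \S2.4 we compare $\Pi(M)$ with $\mcg$
(Theorem~\ref{main}). Diffeomorphisms preserve orientation, and coefficients are
integral unless others are shown.

\subsection{Normal types and surgery}

Kreck \cite{Kreck79} expressed the mapping class group of a $(k-1)$-connected
almost parallelizable $2k$-manifold by two exact sequences. The resulting
extension problems were studied in \cite{Fried,Krylov,Crowley,GRW1,Krannich}.
Products of two spheres were treated by Sato \cite{Sato}, and a class of
6-manifolds by Kreck and Su \cite{KS}. Jin \cite{Jin} recently showed that the
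Torelli group of a simply connected spin 5-manifold without 2-torsion is a spin
bordism group. For general $M$, Sullivan's theorem \cite{Sullivan} describes
$\mcg$ up to finite groups.

Our method is Kreck's modified surgery \cite{Kreck99}. The idea of applying it to
$M\times I$ in order to obtain pseudo-isotopies is taken from \cite{KS}; it is
also used in \cite{Jin}, where its use in dimensions $4q+1$ is suggested. The
lemmas of \S2.3 are variants of arguments of Kreck, and we prove them in the form
we need. The action of self-equivalences on a Thom spectrum is used as in the work
of Galatius and Randal-Williams \cite{GRW2}.

Factor the classifying map of the stable tangent bundle as
$$M\stackrel{\ell}{\lra}B\lra BSO,$$
where $\ell$ is $(n+1)$-connected and the fibre of $B\to BSO$ has no homotopy
groups above degree $n$. Up to exchanging tangent and normal bundles, $B$ is the
{\it normal $n$-type} of $M$. It is simply connected and of finite type. Let $E$
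be the induced oriented bundle over $B$, of a fixed large rank. A {\it
$B$-structure} on a manifold $V$ is an oriented bundle map from the stabilized
tangent bundle of $V$ to $E$. We write $\Omega^B_i=\pi_i(MB)$ for the bordism
groups, where $MB$ is the Thom spectrum of $-E$. A $B$-manifold $V$ is {\it
$q$-connected over $B$} if the map $V\to B$ is $q$-connected.

Let $\cG$ be the monoid of oriented bundle maps $E\to E$ that cover homotopy
equivalences. Obstruction theory gives the following (cf. \cite{Kreck99}, \S2).

\medskip\noindent
(U) {\it The map $h\mapsto h\ell$ is a weak equivalence from $\cG$ to the space of
$(n+1)$-connected $B$-structures on $M$.}
\medskip

We use four further facts. Bordisms between manifolds with boundary are always
products on the boundary.

\medskip\noindent
(S1) A compact $B$-manifold of dimension $j\geq4$ is $B$-bordant, relative to its
boundary, to one that is $[j/2]$-connected over $B$ (\cite{Kreck99}, Corollary 1).

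\medskip\noindent
(S2) Put $\cK(V)=\pi_{q+1}(B,V)$. If $V$ is a simply connected $B$-manifold of
dimension $2q\geq6$, an element of $\cK(V)$ determines a regular homotopy class of
framed immersed $q$-spheres. This gives an intersection form $\lambda$ on $\cK(V)$
and a quadratic refinement $\mu$. For $q$ even $2\mu(x)=\lambda(x,x)$, and for $q$
odd $\mu$ takes values in $\Z_2$. Elements $x_1,\dots,x_g$ can be killed by
simultaneous $B$-surgery on disjoint embedded spheres if and only if all
$\lambda(x_i,x_j)$ and $\mu(x_i)$ vanish (\cite{Wall}, Theorems 1.1 and 5.2).

\medskip\noindent
(S3) A nonsingular $(-1)^q$-quadratic form over $\Z$ has a Lagrangian if and only
if its Witt class in $L_{2q}(\Z)$ is zero. This class is $\sign/8\in\Z$ for $q$
even and the Arf invariant for $q$ odd. Each class is represented by a
parallelizable plumbing whose boundary is a homotopy sphere, and these boundaries
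form $bP_{2q}$. The group $L_{2q+1}(\Z)$ vanishes, which means the following. Let
$\Lambda_0,\Lambda_1$ be two Lagrangians of a nonsingular form. After adding
finitely many hyperbolic planes $\langle e,f\rangle$, with $e$ adjoined to
$\Lambda_0$ and $f$ to $\Lambda_1$, there is a Lagrangian complementary to both
(\cite{KM}; \cite{Ranicki}, Chapter 12).

\medskip\noindent
(S4) Simply connected $h$-cobordisms of dimension at least 6 are products, and
pseudo-isotopic diffeomorphisms of $M$ are isotopic \cite{Cerf}.
\medskip

As usual, $\iota:\Theta_{m+1}\to\mcg$ is defined by diffeomorphisms supported in a
disk. Its image is central.

\subsection{The group $\Pi(M)$}

Let $\cC$ be the category whose objects are closed $B$-manifolds of dimension $m$
and whose morphisms are $B$-bordisms, taken up to $B$-bordism relative to the
boundary. It is a groupoid, and each object has automorphism group
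$\Omega^B_{m+1}$. A structure preserving diffeomorphism defines a morphism, and so
does a path of structures; both are represented by cylinders. Each $h\in\cG$
induces an equivalence $h_*$ of $\cC$, and a path in $\cG$ induces a natural
isomorphism.

\begin{dfn}
An element of $\Pi(M)$ is a pair $(h,w)$, where $h\in\cG$ and $w$ is a morphism
from $(M,\ell)$ to $(M,h\ell)$. We identify $(h,w)$ with $(h',c\circ w)$ whenever
$c$ is the cylinder given by a path from $h$ to $h'$. The product is
$$(h,w)\cdot(h',w')=(hh',\ h_*(w')\circ w).$$
\end{dfn}

By the Pontrjagin--Thom construction, $\Pi(M)$ is the fundamental group of the
homotopy orbit space of $\cG$ acting on $\Omega^{\infty+m}MB$, based at
$(M,\ell)$. We will only need the exact sequence
\begin{equation}\label{piseq}
\pi_1\cG\lra\Omega^B_{m+1}\lra\Pi(M)\lra\pi_0\cG,
\end{equation}
which is immediate from the definition. The image of its last map is the
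stabilizer of $[M,\ell]\in\Omega^B_m$.

Let $f$ be a diffeomorphism of $M$. By (U) we can choose $h\in\cG$ and a path from
$\ell\circ Df$ to $h\ell$, and the space of such choices is weakly contractible.
Let $w_f$ be the diffeomorphism $f^{-1}:(M,\ell)\to(M,\ell\circ Df)$ followed by
this path, and put $t(f)=(h,w_f)$. If $h'$ is chosen for $f'$, then the two paths
combine to a path from $\ell\circ D(ff')$ to $hh'\ell$. Hence we get a
homomorphism
$$t:\mcg\lra\Pi(M).$$
By (S4), {\it a pair $(h,w)$ lies in the image of $t$ exactly when $w$ is
represented by an $h$-cobordism}. Indeed, a trivialization of the $h$-cobordism
supplies $f$, and its $B$-structure supplies the path.

\subsection{Bordisms and $h$-cobordisms}

Let $q\geq3$, and let $Z$ be a $B$-bordism between $2q$-manifolds $V_0$ and $V_1$
which are $q$-connected over $B$. By (S1) we may assume that $Z$ is $q$-connected
over $B$ too. The pairs $(Z,V_i)$ are then $(q-1)$-connected, so $Z$ has a handle
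decomposition with handles of index $q$ and $q+1$ only. The middle level $U$ cuts
$Z$ into pieces $Z_0$ and $Z_1$, where $Z_i$ is obtained from $V_i\times I$ by
attaching $q$-handles. Let $\Lambda_i\subset\cK(U)$ be spanned by the belt spheres
of these handles.

\begin{lem}\label{handles}
For $i=0,1$ the form $\cK(U)$ is the orthogonal sum of a nonsingular form with
Lagrangian $\Lambda_i$ and of $\Lambda_i^\perp/\Lambda_i$. The groups
$\Lambda_i^\perp/\Lambda_i$ and $\cK(V_i)$ are quotients of one group by
homomorphisms that preserve $\lambda$ and $\mu$.
\end{lem}
\begin{proof}
Let $x_1,\dots,x_g$ be the belt spheres of $Z_i$, and let $V^\circ$ be $V_i$
without the attaching regions. Since $(V_i,V^\circ)$ is $q$-connected,
$\cK(V^\circ)\to\cK(V_i)$ is onto. The triples $(B,Z_i,U)$ and $(B,Z_i,V_i)$ give
exact sequences
$$0\lra\Lambda_i\lra\cK(U)\lra\cK(Z_i)\lra0,$$
$$\cK(V_i)\lra\cK(Z_i)\lra\pi_q(Z_i,V_i)=\Z^g\lra0.$$
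The composite $\cK(U)\to\Z^g$ is given by intersection with the $x_j$. It is onto,
so the $x_j$ have dual classes. Together with these classes they span a
nonsingular form, whose orthogonal complement is isometric to
$\Lambda_i^\perp/\Lambda_i$. The sequences also show that $\Lambda_i^\perp$ is the
sum of $\Lambda_i$ and the image of $\cK(V^\circ)$. Thus $\cK(V^\circ)$ is the
required group.
\end{proof}

\begin{lem}\label{odd}
Suppose in addition that $V_0$ and $V_1$ have the same Euler characteristic and
that $\lambda=0$ on $\cK(V_0)$. Then $Z$ is $B$-bordant, relative to its boundary,
to an $h$-cobordism.
\end{lem}
\begin{proof}
The Euler characteristics show that $Z_0$ and $Z_1$ have the same number $g$ of
handles. Let $R$ be the radical of $\lambda$ on $\cK(U)$. By Lemma~\ref{handles}
the form $\lambda$ on $\bar\cK=\cK(U)/R$ is nonsingular of rank $2g$, and the
images $\bar\Lambda_0,\bar\Lambda_1$ are Lagrangians for it.

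If $\mu(R)=0$, then $\mu$ descends to a refinement $\bar\mu$ on $\bar\cK$.
Otherwise $q$ is odd, and we let $\bar\mu$ be any refinement that vanishes on both
$\bar\Lambda_i$. One exists, because $\bar\cK/2$ has a symplectic basis $e_j,f_j$
in which the two Lagrangians are $\langle e_1,\dots,e_g\rangle$ and $\langle
e_1,\dots,e_r,f_{r+1},\dots,f_g\rangle$.

Adding a cancelling pair of handles to $Z$ adds a hyperbolic plane as in (S3). So
we may assume that $(\bar\cK,\lambda,\bar\mu)$ has a Lagrangian complementary to
both $\bar\Lambda_i$. Lift a basis of it to elements $z_j\in\cK(U)$ with
$\mu(z_j)=0$. If $\mu(R)=0$ any lifts will do. Otherwise we correct them, where
necessary, by an element of $R$ with $\mu=1$.

Let $T$ be the trace of $B$-surgery on the $z_j$. The intersection matrix of the
$z_j$ with the belt spheres of $Z_i$ is invertible, and all manifolds involved are
simply connected. Hence $Z_0\cup T$ and $Z_1\cup T$ are $h$-cobordisms. The union
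of $T$ with its reverse is $B$-bordant to $U\times I$. Inserting this union at the
middle level of $Z$ gives a composite of two $h$-cobordisms.
\end{proof}

Now let $V_0,V_1$ have dimension $2q-1$ and be $q$-connected over $B$. We put
$L=0$ if $q$ is odd and $\mu$ is nonzero on $\cK(V_0\times I)$. In all other cases
we put $L=L_{2q}(\Z)$.

\begin{lem}\label{even}
A $B$-bordism $W$ from $V_0$ to $V_1$ has an invariant $\sigma(W)\in L$, which
depends only on its $B$-bordism class relative to the boundary and is additive
under composition. For $q$ even $\sigma(W)=\sign(W)/8$. The invariant vanishes if
and only if $W$ is $B$-bordant, relative to its boundary, to an $h$-cobordism. A
boundary connected sum with a plumbing along $V_1$ adds the class of the plumbing
to $\sigma(W)$.
\end{lem}
\begin{proof}
Make $W$ $q$-connected over $B$. The pairs $(W,V_i)$ are then $(q-1)$-connected.
By duality their homology is concentrated in degree $q$, and the groups
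$P_i=H_q(W,V_i)=\pi_q(W,V_i)$ are free and perfectly paired by intersection. As
$\pi_q(B,V_i)=0$, we have exact sequences
$$\cK(V_i\times I)\lra\cK(W)\lra P_i\lra0.$$
The form $\lambda$ is induced by the pairing of $P_0$ with $P_1$. Consequently its
radical $R$ is the image of $\cK(V_i\times I)$, for either $i$, and
$P=\cK(W)/R\cong P_i$ is nonsingular. If $L\neq0$, then $\mu$ descends to $P$ and
we define $\sigma(W)$ as the Witt class of $P$. For $q$ even $P$ is the
intersection form of $W$ modulo its radical, which gives the signature formula.

If $W'$ is another such representative, we apply Lemma~\ref{handles} to a bordism
between $W$ and $W'$. Modulo its radical, the form of the middle level is the sum
of $P$ and a form with a Lagrangian, and the same holds for $P'$. So $\sigma$ is
well defined. A composite of two such bordisms is again $q$-connected over $B$.
Its form contains the orthogonal sum of the two forms, and equals it by comparison
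of ranks. This proves additivity, and the same argument applies to a sum with a
plumbing. An $h$-cobordism has $P=0$.

Suppose that $\sigma(W)=0$. Then there are $x_1,\dots,x_g\in\cK(W)$ with
$\mu(x_j)=0$ which project to a basis of a Lagrangian of $P$. If $L\neq0$ this
follows from (S3). If $L=0$ we take any Lagrangian for $\lambda$ and correct the
lifts by an element of $R$. Surgery on the $x_j$ keeps $W$ simply connected and
kills $H_*(W,V_0)$: removing the spheres kills their dual classes, and the new
cells kill the $x_j$. The result is an $h$-cobordism.
\end{proof}

\subsection{Comparison of the two groups}

If $m=2q-1$, then $q=n+1$ and Lemma~\ref{even} applies to the bordisms in
Definition 1. It gives a homomorphism $\sigma:\Pi(M)\to L$. We can now state the
main theorem.

\begin{thm}\label{main}
Let $M$ be a closed simply connected smooth manifold of dimension $m\geq5$.

{\rm(a)} If $m$ is odd, the following sequence is exact:
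$$1\lra\mcg\stackrel{t}{\lra}\Pi(M)\stackrel{\sigma}{\lra}L.$$

{\rm(b)} If $m$ is even, the following sequence is exact:
$$bP_{m+2}\stackrel{\iota}{\lra}\mcg\stackrel{t}{\lra}\Pi(M)\lra1.$$
\end{thm}
\begin{proof}
We first find the image of $t$. For odd $m$ it is $\ker\sigma$, by
Lemma~\ref{even} and the last statement of \S2.2. For $m=2n$ we have
$\pi_{n+1}(B,M)=0$. So Lemma~\ref{odd}, with $q=n$, applies to every bordism from
$(M,\ell)$ to $(M,h\ell)$, and $t$ is onto.

Next suppose that $t(f)=1$. This means that there is a $B$-bordism $Z$, relative
to the boundary, between two $B$-manifolds $V_0$ and $V_1$. Both are copies of
$M\times I$ and are $(n+1)$-connected over $B$. The ends of $V_0$ are identified
with $M$ by the identity, while one end of $V_1$ is identified with $M$ by $f$. A
diffeomorphism $V_0\to V_1$ relative to the boundary is therefore a pseudo-isotopy
from the identity to $f^{\pm1}$.

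If $m$ is odd, the $V_i$ have dimension $2(n+1)$ and zero intersection form.
Lemma~\ref{odd} and (S4) show that $f$ is isotopic to the identity. This proves
(a).

If $m$ is even, the $V_i$ have dimension $2(n+1)-1$. Take the boundary connected
sum of $Z$ with a plumbing $N$ of invariant $-\sigma(Z)$. By Lemma~\ref{even} and
(S4), $V_0$ is diffeomorphic to $V_1\#\partial N$ relative to the boundary.
Connected sum of a cylinder with a homotopy sphere $\Sigma$ changes the
identification of one end by $\iota(\Sigma)^{\pm1}$. Hence $f=\iota(\partial
N)^{\pm1}$ in $\mcg$. Conversely, give $\partial N$ a framing that extends over
$N$. Then $(M\times I)\#\partial N$ is an $h$-cobordism which represents the
identity morphism of $(M,\ell)$. It also represents $t(\iota(\partial N)^{\pm1})$,
so $\iota(\partial N)\in\ker t$.
\end{proof}

\noindent\underline{Remark:} For $m\equiv2\pmod4$ the proof identifies an element
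of $\ker t$ as the power $\pm\sign(Z)/8$ of the Milnor sphere. For $M=S^3\times
S^3$ we have $bP_8=\Theta_7$, so $\Pi(M)$ is the Jacobi group of \cite{Krylov}.

\begin{cor}\label{split}
Let $m$ be odd, and let $A$ be the quotient of $\ker(\sigma:\Omega^B_{m+1}\to L)$
by the image of $\pi_1\cG$. There is an exact sequence
$$0\lra A\lra\mcg\lra\pi_0\cG.$$
The image of the last map consists of those $h$ for which there is a bordism from
$(M,\ell)$ to $(M,h\ell)$ with $\sigma=0$. If $m\equiv3\pmod4$ and $[M,\ell]=0$,
then $\mcg\cong A\rtimes\pi_0\cG$.
\end{cor}
\begin{proof}
The first two statements follow from (\ref{piseq}) and Theorem~\ref{main}. Let
$w_0$ be a morphism from the empty manifold to $(M,\ell)$. Then
$h\mapsto(h,h_*(w_0)\circ w_0^{-1})$ is a homomorphism $\pi_0\cG\to\Pi(M)$. The
bordism in this formula is the disjoint union of a manifold and its reverse, so
its signature is zero.
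\end{proof}

\section{Two-connected 7-manifolds}

From now on $M$ is a closed 2-connected 7-manifold, and $\smcg$ is its Torelli
group, the subgroup of $\mcg$ that acts trivially on homology. We first describe
the normal 3-type and introduce a vector space $D(G,k)$. In \S3.2 we construct
bordism classes from $SU(3)$, and in \S3.3 we compute $\Omega^B_8$. The group
$\smcg$ is determined in \S3.4.

We use the homology of $K(\Z,3)$, $K(\Z,4)$ and the spectrum $H\Z$ in low degrees
\cite{Cartan}. We also use that $\Omega^\St_7=0$ and
$\Omega^\St_8=\Z\oplus\Z_2$ \cite{Giambalvo}. The summand $\Z$ is generated by a
manifold of signature 224. The element $\eps$ of order two is the class of the
exotic 8-sphere. Since the unit of $M\St$ is 7-connected,
$\pi_i(M\St\wedge K)=\pi^s_i(K)$ for every 2-connected space $K$ and $i\leq9$.

\subsection{The normal 3-type}

Let $p\in H^4(B\Sp)$ be half the first Pontrjagin class. On a closed spin
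8-manifold, $p$ is characteristic for the intersection form, and
$p^2\equiv\sign\pmod{224}$ \cite{EK}. On $M$ the class $p$ is even, since it
reduces to the Wu class $v_4=0$.

Put $H=H_3(M)\cong H^4(M)$ and $G=H_4(B\Sp,M)$. There is an exact sequence
$$H_4(M)\stackrel{p}{\lra}\Z\lra G\lra H\lra0.$$
Let $k\in G$ be the image of 1, and let $d$ be its order, with $d=0$ if the order
is infinite. Thus $d$ is the divisibility of $p$ modulo torsion. Since
$\Hom(G,\Z_j)=H^4(B\Sp,M;\Z_j)$, we have
\begin{equation}\label{div}
p\in jH^4(M)\iff\mbox{some homomorphism $G\to\Z_j$ takes $k$ to 1.}
\end{equation}
In particular $k\notin2G$, and $d$ is even.

For any finitely generated abelian group $G$ and any $k\in G$, let $B(G,k)$ be the
homotopy fibre of $kp:B\Sp\to K(G,4)$. It is functorial in $(G,k)$, and we keep
the notation $d$ and $H=G/\Z k$ in this generality. The space $B=B(G,k)$ is
2-connected, $\pi_3B=H$, and $\pi_4B$ is the subgroup $d\Z$ of $\pi_4B\Sp$. The
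group $H^4(B;\Q)$ is spanned by $p$. We write $B_j=B(\Z_j,1)$, so that $B_1=B\Sp$
and $B_0=B\St$. Note that $B(G\oplus G',(k,0))=B(G,k)\times K(G',3)$.

The normal 3-type of $M$ is $B(G,k)$. Self-maps of $B$ over $B\Sp$ are classified
by $H^3(B;G)=\Hom(H,G)$, that is, by the endomorphisms of $G$ fixing $k$. Hence
$\pi_0\cG=\Aut(G,k)$. By (U) and the vanishing of $H^2(M;G)$ we have
$\pi_1\cG=\Z_2$. Its generator rotates two trivial summands of the stable tangent
bundle, so it maps to $\eta[M]\in\Omega^B_8$.

\begin{dfn}
Let $D(G,k)$ be the $\Z_2$-vector space generated by symbols $[g]$, $g\in G$,
subject to the following relations: $[0]=0$; the function
$(g,g')\mapsto[g+g']+[g]+[g']$ is bilinear; and $[k-g]=[g]$. We put $u(g)=[2g]$.
\end{dfn}

Let $G[2]$ denote the elements of order at most two, and let $S(H)$ be the space
of symmetric tensors in $H/2\otimes H/2$.

\begin{lem}\label{alg}
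The map $[g]\mapsto\bar g\otimes\bar g$ fits into an exact sequence
$$G/(2G+G[2])\stackrel{u}{\lra}D(G,k)\lra S(H)\lra0.$$
\end{lem}
\begin{proof}
The function $u$ is the diagonal of a symmetric bilinear function, so it is
additive. It vanishes on $2G$ and on $G[2]$. Modulo $u(G)$ we have $[g+2g']=[g]$
and $[g+k]=[k-g]=[g]$. The quotient is therefore the universal target of a
quadratic form on $H/2$, and this is $S(H)$.
\end{proof}

\subsection{Framings of $SU(3)$}

Let $x$ generate $H^3(SU(3))$. The homotopy classes of $B$-structures on $SU(3)$
form an affine space over $H^3(SU(3);G)=G$. Inversion in $SU(3)$ preserves the
orientation, takes $x$ to $-x$, and exchanges the left and right invariant
framings. These two framings differ by the adjoint representation, that is, by
$\pm3k$. After twisting the left invariant framing by a suitable multiple of the
standard representation, we obtain a framing which we take as origin and for which
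inversion acts by $g\mapsto k-g$.

With this framing, let $r(g)\in\pi^s_8(K(G,3))$ be the reduced class of
$(SU(3),gx)$. Let $s(g)\in\Omega^B_8$ be its image under the inclusion of the
fibre $K(G,3)\to B$. Thus $s(g)$ is the difference of the bordism classes of the
structures $g$ and $0$, and
\begin{equation}\label{sym}
s(k-g)=s(g).
\end{equation}

\begin{lem}\label{su}
The function $r$ is quadratic, that is, $r(g+g')-r(g)-r(g')$ is bilinear, and
$2r=0$. The group $\pi^s_8(K(\Z,3))\cong\Z_2\oplus\Z_2$ has basis $r(1),r(2)$, and
$s(2)=\eps$ in $\Omega^{B_0}_8=\Omega^\St_8$. If $G$ is free, the classes $r(g)$
generate $\pi^s_8(K(G,3))$.
\end{lem}
\begin{proof}
Put $K=K(\Z,3)$, with fundamental class $\kappa$. The function $r$ is quadratic
because $K\wedge K\wedge K$ is 8-connected.

For $B_0$ the function $s$ takes values in $\{0,\eps\}$, and $s(1)=s(0)=0$ by
(\ref{sym}). It is not constant. Indeed, the left invariant framing represents
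$\bar\nu\in\pi^s_8$ (see \cite{Minami}), which maps to $\eps$. On the other hand
$SU(3)$ bounds a $D^4$-bundle over $S^5$, which is stably parallelizable. A
quadratic function on $\Z$ vanishing at $0$, $1$ and $2$ is zero, so $s(2)=\eps$.

The groups $H_i(K)$ for $i=3,\dots,9$ are $\Z,0,\Z_2,0,\Z_3,\Z_2,\Z_2$. In the
Atiyah--Hirzebruch spectral sequence for $\pi^s_*(K)$, the nonzero terms of total
degree 8 are $E_{8,0}$, $E_{6,2}$ and $E_{5,3}$, each of order two. The class
$Sq^4Sq^2\kappa$ has nonzero Bockstein $(Sq^2\kappa)^2$, so it is nonzero on the
generator of $H_9(K)$. That generator is thus not spherical in $K/K^{(4)}$, even
stably, and it supports a differential $d_i$ with $i\leq4$. Hence $\pi^s_8(K)$ has
order at most 4. Now $xSq^2x\neq0$ on $SU(3)$. So the number $\kappa Sq^2\kappa$
takes the values $1,0$ on $r(1),r(2)$, while the map to $\Omega^\St_8$ takes the
values $0,\eps$. This gives the basis. Since $r(g)$ is the image of $r(1)$ under
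$g:\Z\to G$, we get $2r=0$.

A product of copies of $K$ splits stably into smash powers, so it remains to
consider $K\wedge K$. Its homology in degrees $6,7,8$ is $\Z,0,\Z_2^2$, and
$Sq^2(\kappa\otimes\kappa)\neq0$. The spectral sequence gives $\pi^s_8(K\wedge
K)=\Z_2$. For a basis $e,e'$ of $\Z^2$, the element $r(e+e')-r(e)-r(e')$ is
detected by $\kappa\otimes Sq^2\kappa$, so it is the generator.
\end{proof}

By (\ref{sym}) and Lemma~\ref{su}, the formula $[g]\mapsto s(g)$ defines a natural
homomorphism $s:D(G,k)\to\Omega^B_8$. It takes $u(k)$ to the image of $\eps$.

\subsection{The group $\Omega^B_8$}

We begin with the spaces $B_j$. Part (b) of the next lemma corresponds to the
theorem of Crowley and Nagy on inertia groups of 3-connected 8-manifolds (see
\cite{Nagy,SZ}). We include a direct proof.

\begin{lem}\label{Bj}
{\rm(a)} $\Omega^{B_j}_7=0$ for even $j$.

{\rm(b)} The image of $\eps$ in $\Omega_8^{B_4}$ is nonzero.

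{\rm(c)} For $K=K(\Z_4,3)$ the map $\pi^s_8(K)\to\pi_8(MB_2\wedge K)$ is
injective.
\end{lem}
\begin{proof}
For $j\geq1$ let $y\in H^4(B_j)$ be the generator with $p=jy$. The fibre of
$y:B_j\to K(\Z,4)$ is $B\St$. Let $C_j$ be the cofibre of $M\St\to MB_j$. By the
Thom isomorphism, its homology in degrees $4,\dots,9$ is that of $K(\Z,4)$, namely
$\Z,0,\Z_2,0,\Z\oplus\Z_3,0$. The homology of $\Sigma^4H\Z$ in degrees
$4,\dots,10$ is $\Z,0,\Z_2,0,\Z_6,0,\Z_2$. If $U_E$ is the Thom class, then
$$Sq^2(yU_E)=(Sq^2y)U_E,\qquad Sq^4(yU_E)=(1+j)y^2U_E,$$
and $P^1(yU_E)=(P^1y+cy^2)U_E\neq0$ modulo 3, for some constant $c$. So the map
$yU_E:C_j\to\Sigma^4H\Z$ is 7-connected, and it is 8-connected for even $j$. In
the latter case $\pi_7C_j=0$, and (a) follows from $\Omega^\St_7=0$.

The natural map $C_{2j}\to C_j$ covers multiplication by 2 on $\Sigma^4H\Z$, and
it commutes with the boundary maps to $\Sigma M\St$.

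For (c), the kernel is the image of $\pi_9(C_2\wedge K)=H_5(K)=\Z_2$. The boundary
map factors through $\pi_9(C_1\wedge K)=H_5(K)$ by multiplication by 2, so it is
zero.

For (b), let $\Phi_j$ be the fibre of $C_j\to\Sigma^4H\Z$, for $j=2,4$. It is
7-connected, $\pi_9\Phi_j=\pi_9C_j$, and $H_9(\Phi_j)$ is a quotient of
$H_{10}(\Sigma^4H\Z)=\Z_2$. Hence $\Phi_4\to\Phi_2$ is zero on $H_9$, and the
image of $\pi_9\Phi_4$ lies in $\eta\cdot\pi_8\Phi_2$. The boundary map
$\pi_9C_4\to\Omega^\St_8$ therefore has image in $\eta\cdot\Omega^\St_7=0$.
\end{proof}

\begin{thm}\label{bord}
Let $B=B(G,k)$ with $k\notin2G$. The signatures of the elements of $\Omega^B_8$
form the group $\gcd(2d^2,224)\Z$, and there is an exact sequence
$$0\lra D(G,k)\stackrel{s}{\lra}\ker(\sign)\stackrel{p^2}{\lra}
\lcm(2d^2,224)\Z\lra0.$$
The map $u$ of Lemma~\ref{alg} is injective.
\end{thm}
\begin{proof}
{\it Characteristic numbers.} Modulo torsion we can write $p=dy$ in $H^4(B)$. On a
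closed 8-dimensional $B$-manifold we have $y^2\equiv py=dy^2\equiv0\pmod2$. Hence
$p^2\in2d^2\Z$ and $\sign\equiv p^2\pmod{224}$. Conversely, each pair of integers
with these properties is realized by a 3-connected manifold \cite{Wall62,EK}. Its
form is a sum of copies of $\pm E_8$ and a hyperbolic plane, on which $p=d(1,a)$.
Such a manifold has a $B_d$-structure, and hence a $B$-structure. This proves the
statements about $\sign$ and $p^2$.

{\it Generators.} Let $X$ be a closed $B$-manifold with $\sign=p^2=0$. By (S1) we
may take it 2-connected.

\begin{claim}
After $B$-surgeries we may assume that $H^4(B)\to H^4(X)$ is zero.
\end{claim}
\noindent Let $o\in H^4(B)$. By the Hurewicz theorem, the Poincar\'e dual of $o$
in $X$ is represented by some $z\in\pi_4X$. Since $o$ is a rational multiple of
$p$, the numbers $po$ and $o^2$ vanish. The first shows that $z$ is trivial in
$\pi_4B$, and the second that $z$ has self-intersection zero. By (S2) we can do
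$B$-surgery on $z$. Let $X^\circ$ be the complement of the embedded sphere and
$X'$ the result of the surgery. The class $o$ vanishes on $X^\circ$, and
$H^4(X')\to H^4(X^\circ)$ is injective because $H^4(D^5\times S^3,S^4\times
S^3)=0$. So $o$ vanishes on $X'$, and so does each class that vanished on $X$. The
manifold $X'$ is 2-connected and has $p^2=0$. Repeating this for finitely many
generators of $H^4(B)$ proves the claim.

Choose a free group $F$ of finite rank and a surjection $\Z\oplus F\to G$ taking
$(1,0)$ to $k$. It induces a principal fibration $B\St\times K(F,3)\to B$, which
is classified by finitely many classes in $H^4(B)$. By the claim the structure of
$X$ lifts. So $[X]$ comes from $\Z_2\eps\oplus\pi^s_8(K(F,3))$, and by
Lemma~\ref{su} it lies in the image of $s$.

{\it Injectivity.} The numbers $\langle xSq^2x',[X]\rangle$, for $x,x'\in
H^3(B;\Z_2)$, define a homomorphism $\tau:\Omega^B_8\to H/2\otimes H/2$ with
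$\tau(s(g))=\bar g\otimes\bar g$. By Lemma~\ref{alg} it is enough to show that
$s(2g)\neq0$ for $g\notin2G+G[2]$. For such $g$ there is a homomorphism
$a:G\to\Z_4$ with $a(g)$ odd.

If $a(k)$ is odd, we may assume that $a(k)=1$. The induced map $B\to B_4$ takes
$s(2g)$ to $\eps$, which is nonzero by Lemma~\ref{Bj}(b).

If $a(k)$ is even, choose $\psi:G\to\Z_2$ with $\psi(k)=1$. Adding $2\psi$ to $a$
if necessary, we may assume that $a(k)=0$. We obtain a map
\begin{equation}\label{test}
(\psi,a):B\lra B_2\times K(\Z_4,3).
\end{equation}
Since $u$ is additive and vanishes on elements of order two, this map takes
$s(2g)$ to the image $u_0$ of $r(2)\in\pi^s_8(K(\Z_4,3))$. The class $r(2)$ is
nonzero, as it maps to $\eps$ in $\Omega_8^{B_4}$. By Lemma~\ref{Bj}(c), $u_0$ is
nonzero as well.
\end{proof}

We identify $D(G,k)$ with its image, the torsion subgroup of $\Omega^B_8$. It
remains to locate $\eta[M]$ in it.

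\begin{lem}\label{eta}
If $p\in4H^4(M)$, then $\eta[M]=0$. Otherwise $\eta[M]=u(\hat y)\neq0$, where
$\hat y\in G$ lifts the Poincar\'e dual of a class $y$ with $2y=p$.
\end{lem}
\begin{proof}
For any $z\in\Omega_7^B$ the class $\eta z$ is torsion and $\tau(\eta z)=0$, since
the classes $x,x'$ are pulled back from a 7-manifold. Hence $\eta z=u(g_0)$ for
some $g_0\in G$.

Suppose that some $a_1:G\to\Z_4$ has $a_1(k)=1$. The homomorphisms $a$ with $a(k)$
odd then detect all of $G/(2G+G[2])$, because we may add $a_1$ to any of the
others. Each of them gives, up to sign, a map to $B_4$, and $\Omega_7^{B_4}=0$. So
$a(g_0)$ is even for all of them, and $\eta\cdot\Omega_7^B=0$. By (\ref{div}) this
proves the first statement. Applied to $B\St\times K$ with $K=K(\Z_4,3)$, it also
shows that $\eta\cdot\pi^s_7(K)=0$.

Now let $p\notin4H^4(M)$. Every $a:G\to\Z_4$ has $a(k)$ even, so the maps
(\ref{test}) detect $u(G)$. Consider the exact sequence
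$$\pi^s_7(K)\lra\pi_7(MB_2\wedge K)\stackrel{e}{\lra}\pi_7(C_2\wedge K)=\Z_4.$$
The image $z$ of $[M]$ lies in the middle group by Lemma~\ref{Bj}(a). We have
$e(z)=\pm a(\hat y)$, where $y$ is pulled back from $B_2$.

\begin{claim}
There is an element $z_0$ with $e(z_0)=1$ and $\eta z_0=u_0$.
\end{claim}
\noindent The Thom spectrum over the generator of $\pi_4B_2$ is
$Y=S^0\cup_{2\nu}e^4$, where $\nu$ generates $\pi^s_3$. Let $K_0=K(\Z,3)$ and let
$\alpha$ generate $\pi^s_3(K_0)$. We have $\eta\alpha=0$, and $2\nu\alpha=0$
because $2\nu$ comes from $\pi_6(S^3)$. So $\alpha$ lifts to an element
$z_1\in\pi_7(Y\wedge K_0)$, and $\eta z_1$ is the image of an element $b$ of the
Toda bracket $\langle2\nu,\alpha,\eta\rangle\subset\pi^s_8(K_0)$. The map
$\Sigma^\infty K_0\to M\St$ takes $\alpha$ to a generator of $\pi_3$. The bracket
$\langle2\nu,\nu,\eta\rangle$ in $\pi^s_8$ contains Toda's element $\epsilon$
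\cite{Toda,Isaksen}, which maps to $\eps$. In $M\St$ the indeterminacy is zero,
as $\Omega_5^\St=\Omega_7^\St=0$. Thus $b\neq0$. The number $\kappa Sq^2\kappa$
vanishes on $\eta z_1$, so $b=r(2)$ by Lemma~\ref{su}. The image $z_0$ of $z_1$
proves the claim.

Since $z-e(z)z_0$ comes from $\pi^s_7(K)$, we get $\eta z=a(\hat y)u_0$. Hence
$a(g_0)\equiv a(\hat y)\pmod2$ for every $a$, and $\eta[M]=u(\hat y)$. The choice
of $y$ and of its lift changes $\hat y$ only by an element of $2G+G[2]$. Finally
$\hat y\notin2G+G[2]$, since otherwise $p=2y$ would be divisible by 4.
\end{proof}

\subsection{The Torelli group}

By Corollary~\ref{split} we still have to decide which elements of $\Aut(G,k)$
that act trivially on $H$ come from diffeomorphisms. For $\chi\in
H^3(M)=\Hom(H,\Z)$ put $\varphi_\chi(g)=g+\chi(\bar g)k$. This automorphism
depends exactly on the class of $\chi$ in $H^3(M)/dH^3(M)$.

\begin{lem}\label{chi}
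The image of $\smcg$ in $\Aut(G,k)$ consists of the $\varphi_\chi$ with $\chi$ in
the group
$$\cX=\big\{\chi\in H^3(M)/dH^3(M)\ :\
(d+2)\langle\chi\cup p,[M]\rangle\equiv0\ \ {\rm mod}\ \gcd(2d^2,224)\big\}.$$
\end{lem}
\begin{proof}
An element $\varphi$ of the image has the form $g\mapsto g+\psi(\bar g)$ with
$\psi:H\to\Z k$. If $d=0$, it is some $\varphi_\chi$. Let $d\neq0$. The
automorphism $\varphi$ acts trivially on $H^4(B)\subset H^4(M)$. Since
$H^5(B\Sp)=0$, this group surjects onto $H^4(K(G,3))=\Ext(G,\Z)$. So $\varphi$ is
the identity on the torsion of $G$, and $\psi$ vanishes on the torsion of $H$.
Hence again $\varphi=\varphi_\chi$ for an integral class $\chi$.

Next we show that every $\varphi_\chi$ fixes $[M,\ell]\in\Omega_7^B$. Let
$K_0=K(\Z,3)$ act on the fibres of $B\to B\Sp$ through $k$. The difference
$[M,\varphi_\chi\ell]-[M,\ell]$ is the image, under this action, of the class of
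$(M,\ell,\chi)$ in $\pi_7(MB\wedge K_0)$. The inclusion $\Z k\subset G$ gives a
map $B_d\to B$ which is compatible with the action and is onto on $H_4$. The
cofibre $C$ of $MB_d\to MB$ is therefore 2-connected with $H_4(C)=0$, and
$\pi_7(C\wedge K_0)=H_4(C)=0$. So our class comes from $\pi_7(MB_d\wedge K_0)$,
and the difference comes from $\Omega_7^{B_d}=0$.

Let $W$ be a $B$-bordism from $(M,\ell)$ to $(M,\varphi_\chi\ell)$. Glue its ends
by the identity to get a closed spin manifold $X$ with
$$\sign(W)=\sign(X)\equiv p^2[X]\pmod{224}.$$
Let $\delta:H^3(M)\to H^4(X)$ be the coboundary map. The $B$-structure trivializes
$kp$ on $W$, and the trivializations at the two ends differ by $k\chi$. Hence
$kp=\pm k\,\delta\chi$ in $H^4(X;G)$. Evaluating on integral cycles, we see that
$$p=dy\pm\delta\chi$$
modulo torsion, for some $y\in H^4(X)$. Put $j=\pm\langle\delta\chi\cup
y,[X]\rangle$, with the same sign. Then $dj=\pm\langle\chi\cup p,[M]\rangle$ and
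$y^2\equiv py\equiv j\pmod2$. As $(\delta\chi)^2=0$, we obtain
$$p^2[X]=d^2y^2+2dj\equiv\pm(d+2)\langle\chi\cup p,[M]\rangle\pmod{2d^2}.$$
By Theorem~\ref{bord}, changing $W$ by a closed $B$-manifold changes its signature
by an arbitrary multiple of $\gcd(2d^2,224)$. So $W$ can be chosen with signature
zero if and only if $\chi\in\cX$. Corollary~\ref{split} finishes the proof.
\end{proof}

Crowley and Nordstr\"om proved that the image of $\mcg$ in $\Aut H^4(M)$ is the
group $\Aut_M$ of automorphisms preserving $p$, the quadratic linking family and
the generalized Eells--Kuiper invariant (\cite{CN}, Theorem 1.3). Combining this
with the results above, we obtain the analogue of Kreck's two exact sequences in
dimension seven.

\begin{thm}\label{seven}
Let $M$ be a closed 2-connected 7-manifold and $H=H_3(M)$. Put $b=\dim H/2H$ and
$b'=\dim H/(2H+H[2])$. There are exact sequences
$$1\lra\smcg\lra\mcg\lra\Aut_M\lra1,$$
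$$0\lra\Z^c\oplus\Z_2^{\,r}\lra\smcg\lra\cX\lra0.$$
Here $c=0$ if $p$ is torsion and $c=1$ otherwise,
$\Z_2^{\,r}=D(G,k)/\langle\eta[M]\rangle$, and
$$r=\frac{b(b+1)}2+b'+
\begin{cases}\phantom{-}1&\mbox{if }p\in4H^4(M),\\
-1&\mbox{if }p\notin4H^4(M).\end{cases}$$
The exotic 8-sphere defines a nontrivial mapping class of $M$ if and only if
$p\in4H^4(M)$.
\end{thm}
\begin{proof}
The second sequence follows from Corollary~\ref{split}, Theorem~\ref{bord} and
Lemma~\ref{chi}. The space $S(H)$ has dimension $b(b+1)/2$. Since $k\notin2G$,
every element of $H[2]$ lifts to $G[2]$. So $G/(2G+G[2])$ is an extension of
$H/(2H+H[2])$ by the span of $k$. By (\ref{div}), this span is nonzero exactly
when $p\in4H^4(M)$. Lemmas~\ref{alg} and~\ref{eta} now give $r$. The exotic sphere
corresponds to $u(k)$, which gives the last statement.
\end{proof}

The extensions in Theorem~\ref{seven} are those of the subgroup
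$\ker\sigma\subset\Pi(M)$. In the case closest to $S^3\times S^3$, the group is a
semidirect product.

\begin{cor}
Let $M$ be the connected sum of $b$ copies of $S^3\times S^4$, and let
$G=\Z\oplus\Z^b$ and $k=(1,0)$. Then
$$\mcg\cong D(G,k)\rtimes\big(\Z^b\rtimes GL_b(\Z)\big),$$
where $\Z^b\rtimes GL_b(\Z)=\Aut(G,k)$ acts by $\varphi[g]=[\varphi(g)]$, and
$D(G,k)$ has dimension $(b+1)(b+2)/2$.
\end{cor}
\begin{proof}
Here $B=B\St\times K(\Z^b,3)$. A 4-connected $B$-structure on $M$ extends over the
boundary connected sum of $b$ copies of $S^3\times D^5$. Apply
Corollary~\ref{split} and Theorem~\ref{seven}.
\end{proof}

\end{document}
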